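\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=16cm,textheight=22cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}{\mathfrak}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
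\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Kostant--Kumar modules for arbitrary Kac--Moody algebras]{Kostant--Kumar modules for arbitrary Kac--Moody algebras: presentation and excellent filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gupta, Raghavan and Viswanath found generators and relations for the Kostant--Kumar modules $K(\lambda,w,\mu)$ of a complex Kac--Moody algebra of finite or symmetric type. We prove such a presentation for every generalized Cartan matrix, symmetrizable or not, and over every commutative ring. Over $\CC$ finitely many explicit relations suffice. In the same generality, we answer Joseph's question on excellent filtrations: the tensor product of a Demazure module with a dominant character is filtered by Demazure modules. The proofs rest on a wall-crossing sequence for Demazure modules whose highest weight is allowed to be real.
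\end{abstract}

\maketitle

\section{Introduction}

Let $\lie g$ be a complex Kac--Moody algebra with Weyl group $W$. Write $V(\lambda)$ for the largest integrable module with dominant integral highest weight $\lambda$; it is irreducible when $\lie g$ is symmetrizable. Each $w\in W$ determines an extremal vector $v_{w\mu}\in V(\mu)$, a Demazure module $V_w(\mu)=\lie{Ub}\,v_{w\mu}$, and a Kostant--Kumar module
\[
K(\lambda,w,\mu)=\lie{Ug}\,(v_\lambda\otimes v_{w\mu})\subseteq V(\lambda)\otimes V(\mu).
\]
The last of these were central to the proofs of the Parthasarathy--Ranga Rao--Varadarajan (PRV) conjecture by Kumar \cite{Ku2} and Mathieu \cite{M2}. Their decomposition in terms of paths is studied in \cite{KRV}.

Gupta, Raghavan and Viswanath \cite[Theorem 4.2]{GRV} recently determined the annihilator of $v_\lambda\otimes v_{w\mu}$ when $\lie g$ is finite-dimensional or has a symmetric Cartan matrix. They expect the result to hold for all symmetrizable $\lie g$. The obstacle in their argument is a question of Joseph \cite[\S5.8]{J1}: does $v_\lambda\otimes V_w(\mu)$ have an \emph{excellent filtration}, that is, a filtration whose quotients are Demazure modules? In finite type the answer is yes, by work of Polo \cite{Po} and Mathieu \cite{M3,M4}; see also \cite{vdK}. Joseph \cite{J2,J3} treated simply-laced Kac--Moody algebras using global bases and a positivity theorem of Lusztig, and it is his work that \cite{GRV} invokes in the symmetric case. The analogous statement for crystals is known for all symmetrizable $\lie g$ \cite{J2,LLM}.

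In this paper we prove both the presentation and the existence of excellent filtrations with no hypothesis on the generalized Cartan matrix, and over any commutative ring $R$. The main results are as follows.

\medskip
\noindent\textbf{I. A presentation by generators and relations.}
Let $C(w)$ be the set of positive real roots $\beta$ with $\ell(s_\beta w)=\ell(w)-1$. We show that the annihilator of $v_\lambda\otimes v_{w\mu}$ in $\lie{Ug}$ is generated by
\begin{gather*}
e_\beta^{\,1-\pair{w\mu}{\beta^\vee}}\quad(\beta\in C(w)),\qquad
f_i^{\,1+\pair{\lambda}{\alpha_i^\vee}+\max(0,\pair{w\mu}{\alpha_i^\vee})}\quad(\alpha_i\text{ simple}),\\
\lie n^+\cap w\lie n^+,\qquad h-\pair{\lambda+w\mu}{h}\quad(h\in\lie h).
\end{gather*}
With divided powers in place of powers, the same holds over $R$ (Theorem~\ref{thm:pres}). These relations form a subset of those in \cite{GRV}, so the expectation stated there is confirmed. Over $\CC$ an explicit finite subset of them is already enough (Corollary~\ref{cor:finite}).

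\medskip
\noindent\textbf{II. Excellent filtrations.}
We prove that $v_\lambda\otimes V_w(\mu)$ has an excellent filtration over $\ZZ$, and hence over $R$ (Theorem~\ref{thm:excellent}). It follows that $K(\lambda,w,\mu)$ has a filtration by Weyl modules, with multiplicities independent of $R$ (Theorem~\ref{thm:weyl}).

\medskip
\noindent\textbf{III. Demazure modules with real exponents.}
The defining relations of a Demazure module still make sense when its highest weight is replaced by a real weight $\nu$. The resulting module is dual to the space of sections of a rounded-down real divisor on a Bott--Samelson variety. We let $\nu$ move towards $-\rho$ along a generic line. Each time the module changes, it loses a submodule of the same kind attached to a shorter element of $W$ (Theorem~\ref{thm:wall}). We follow the line until a certain auxiliary weight reaches a wall of the dominant chamber, and there we split off a Demazure functor. This produces the excellent filtration by induction on length. Neither Frobenius splitting nor canonical bases are used.

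The method has several antecedents. Its combinatorics is that of Littelmann's paths \cite{Li} and of the alcove model of Lenart and Postnikov \cite{LP}. Restriction to Schubert divisors is the basis of Polo's work \cite{Po} and of the filtrations in \cite{M5}. Rounding real divisors is a standard device in birational geometry, and in characteristic zero the vanishing statement in Theorem~\ref{thm:wall} is a case of the Kawamata--Viehweg theorem. Along the way we recover known theorems on ordinary Demazure modules, which we identify as such.

\medskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:prelim} collects the standard facts that we use. Part III is carried out in Section~\ref{sec:real}, Part II in Section~\ref{sec:excellent}, and Part I in Section~\ref{sec:pres}. Section~\ref{sec:appl} gives applications to Weyl filtrations, multiplicities and canonical morphisms.

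\medskip
\noindent\textbf{Tool and computational resource disclosure:}
This paper, including its proofs, was produced by a language model. No computer calculations are involved.

\section{Preliminaries}\label{sec:prelim}

\subsection{}
Fix a generalized Cartan matrix $(a_{ij})_{1\le i,j\le n}$. Choose a lattice $P$ with dual $P^\vee$, linearly independent simple roots $\alpha_i\in P$, coroots $\alpha_i^\vee\in P^\vee$ and weights $\Lambda_i\in P$, such that $\pair{\alpha_j}{\alpha_i^\vee}=a_{ij}$ and $\pair{\Lambda_j}{\alpha_i^\vee}=\delta_{ij}$. Let $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$ be the Lie algebra given by the Chevalley--Serre relations, with $\lie h=\CC\otimes P^\vee$. Let $\Delta^\pm$ be its sets of positive and negative roots, and put $\rho=\sum\Lambda_i$.

An element $\nu$ of $P_\RR=\RR\otimes P$ is \emph{dominant} if all $\pair{\nu}{\alpha_i^\vee}\ge0$, and \emph{strictly dominant} if all these numbers are positive. The dominant elements of $P$ form the set $P^+$. We write $\le$ for both the dominance order on $P$ and the Bruhat order on $W$, and $s_i*x$ for the longer of $x$ and $s_ix$. For $x\in W$ set
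\[
I(x)=\Delta^+\cap x\Delta^-,\qquad \Psi(x)=\Delta^+\cap x\Delta^+,\qquad
C(x)=\{\beta\in I(x):\ell(s_\beta x)=\ell(x)-1\},
\]
and let $\lie n_x=\bigoplus_{\alpha\in\Psi(x)}\lie g_\alpha$. As in \cite{GRV}, for a positive real root $\alpha$ put
\[
p_\alpha(\xi)=\max(0,-\pair{\xi}{\alpha^\vee}),\qquad q_\alpha(\xi)=\max(0,\pair{\xi}{\alpha^\vee}).
\]

\subsection{}
Let $\UU=\UU^-\otimes\UU^0\otimes\UU^+$ be the subring of $\lie{Ug}$ generated by the divided powers $e_i^{(m)},f_i^{(m)}$ and the elements $\binom hm$ with $h\in P^\vee$; see \cite[\S2]{Ro} or \cite{Mar}. For a positive real root $\alpha$, let $e_\alpha,f_\alpha$ generate $\lie g_{\pm\alpha}\cap\UU$. Their divided powers lie in $\UU$. We put
\[
\NN_x=\UU\cap\lie n_x\,\lie{Un}_x,
\]
the augmentation ideal of the integral form of $\lie{Un}_x$.

The letter $R$ denotes a commutative ring, and $k$ an algebraically closed field. We write $\UU_R=R\otimes\UU$, and likewise for $\UU^\pm$. All modules are graded by $P$, with $\UU^0$ acting through the grading. The $\UU_R^+$-module of rank one and weight $\xi$ is denoted $R_\xi$.

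For $\mu\in P^+$, the $\lie g$-module $V(\mu)$ is generated by a vector $v_\mu$ of weight $\mu$ with the relations $e_iv_\mu=0$ and $f_i^{\pair{\mu}{\alpha_i^\vee}+1}v_\mu=0$. The \emph{Weyl modules} are $V(\mu)_\ZZ=\UU v_\mu$ and $V(\mu)_R=R\otimes V(\mu)_\ZZ$. The weight space of weight $w\mu$ in $V(\mu)_\ZZ$ has rank one. A generator $v_{w\mu}$ of it generates $V(\mu)_\ZZ$ over $\UU$. Define
\[
V_w(\mu)_R=\UU_R^+v_{w\mu},\qquad
K(\lambda,w,\mu)_R=\UU_R(v_\lambda\otimes v_{w\mu})\subseteq V(\lambda)_R\otimes_RV(\mu)_R .
\]
An \emph{excellent filtration} of a $\UU_R^+$-module is a finite filtration by graded submodules whose quotients have the form $V_u(\gamma)_R$, with $u\in W$ and $\gamma\in P^+$. The zero module has one.

We pass from fields to rings by applying the following observation to weight spaces.

\begin{lemma}\label{lem:split}
Let $\phi\colon Y\to N$ be a homomorphism of finitely generated abelian groups, with $N$ free. If $k\otimes\phi$ is injective for every $k$, then $\phi$ is a split injection.
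\end{lemma}

\begin{proof}
The torsion subgroup of $Y$ is a direct summand killed by $\phi$. It therefore vanishes modulo every prime, and so is zero. The elementary divisors of $\phi$ are then prime to every prime.
\end{proof}

\subsection{}\label{sec:functors}
Fix $k$; we drop it from the notation for modules. Let $B=T\ltimes U$ and $P_i\supset B$ be Mathieu's Borel and minimal parabolic group schemes over $k$; see \cite{M1,M2}, \cite[\S3]{Ro}, or \cite{Ku3} for $k=\CC$. The ring $k[U]$ is the graded dual of $\UU_k^+$, and $P_i/B\cong\mathbb P^1$. A rational $B$-module is the same as a locally finite graded $\UU_k^+$-module. A rational $P_i$-module is the same as a locally finite graded module for the algebra generated by $\UU_k^0$, $\UU_k^+$ and the $f_i^{(m)}$.

For a finite-dimensional $B$-module $M$, set
\[
\DD_i^qM=\bigl(R^q\ind_B^{P_i}M^*\bigr)^*,\qquad \DD_i=\DD_i^0 .
\]
These are the Demazure functors of \cite{J1}. They vanish for $q>1$. We extend them to rational $B$-modules by direct limits. The following properties are Frobenius reciprocity, the tensor identity and the cohomology of line bundles on $\mathbb P^1$ \cite[I.3--I.5]{Ja}.
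\begin{enumerate}
\item[(D1)] The functor $\DD_i$ is left adjoint to restriction from $P_i$ to $B$. An exact sequence $0\to M'\to M\to M''\to0$ gives an exact sequence
\[
\DD_i^1M'\to\DD_i^1M\to\DD_i^1M''\to\DD_iM'\to\DD_iM\to\DD_iM''\to0 .
\]
\item[(D2)] If $N$ is a $P_i$-module, then $\DD_i^q(M\otimes N)=\DD_i^qM\otimes N$. In particular $\DD_iN=N$ and $\DD_i^1N=0$, and $B$-linear maps between $P_i$-modules are $P_i$-linear.
\item[(D3)] If $N$ is a $P_i$-module and $\pair{\eta}{\alpha_i^\vee}=-1$, then $\DD_i^q(k_\eta\otimes N)=0$ for all $q$.
\end{enumerate}

Let $\II$ be the category of rational $B$-modules that extend to $P_i$ for every $i$. Choose a sequence $i_1,i_2,\dots$ in which every index occurs infinitely often, and put
\[
\DD_\infty M=\varinjlim\,\bigl(M\to\DD_{i_1}M\to\DD_{i_2}\DD_{i_1}M\to\cdots\bigr).
\]
For each $i$, a cofinal part of this system consists of $P_i$-modules, so $\DD_\infty M\in\II$. By (D1), $\DD_\infty$ is left adjoint to the inclusion of $\II$. It is therefore independent of the sequence and commutes with direct limits. Moreover
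\begin{equation}\label{eq:Dinf}
\DD_\infty\DD_iM=\DD_\infty M,\qquad \DD_\infty(M\otimes N)=\DD_\infty M\otimes N\quad(N\in\II).
\end{equation}

Call a $\UU_k$-module \emph{integrable} if $\UU_k^+$ acts locally finitely and each vector is killed by $f_i^{(m)}$ for all $i$ and all large $m$. Such a module $N$ lies in $\II$. A $B$-linear map $M\to N$ thus extends to $\DD_\infty M\to N$, and the image of the extension is the $\UU_k$-submodule generated by the image of $M$.

\subsection{}\label{sec:BS}
Let $\bx=(i_1,\dots,i_\ell)$ be a word, not necessarily reduced, with product $x=s_{i_1}\cdots s_{i_\ell}$. Write $\bx[j]$ for $\bx$ with its $j$th letter deleted. The Bott--Samelson variety
\[
Z_\bx=P_{i_1}\times^B\cdots\times^BP_{i_\ell}/B
\]
is smooth and projective. The $B$-stable divisors $Z_j=\{p_j\in B\}\cong Z_{\bx[j]}$ cross normally. For $\eta\in P$, let $L_\eta$ be the line bundle attached to the character $-\eta$ of the last copy of $B$. Its restriction to $Z_j$ is the bundle $L_\eta$ of $Z_{\bx[j]}$. For $\nu\in P_\RR$ define
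\[
m_j(\nu)=\pair{s_{i_{j+1}}\cdots s_{i_\ell}\nu}{\alpha_{i_j}^\vee},\qquad E_\bx(\nu)=\sum_jm_j(\nu)Z_j .
\]

If $E$ is an integral combination of the $Z_j$, we let $B$ act on $\OO(E)$ through its action on rational functions. On $P_i/B$, the bundle $L_\eta$ has a rational section that is a $B$-eigenvector of weight $-s_i\eta$, with divisor $\pair{\eta}{\alpha_i^\vee}$ times the base point. By induction on $\ell$ this gives a $B$-equivariant isomorphism
\begin{equation}\label{eq:L}
L_\eta\cong k_{-x\eta}\otimes\OO(E_\bx(\eta))\qquad(\eta\in P).
\end{equation}

Now suppose that $\bx$ is reduced. Then $I(x)$ consists of the roots $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. The roots $\gamma_j=-x^{-1}\beta_j$ are positive and distinct, and
\begin{equation}\label{eq:m}
m_j(\nu)=-\pair{x\nu}{\beta_j^\vee}=\pair{\nu}{\gamma_j^\vee}.
\end{equation}
The word $\bx[j]$ has product $s_{\beta_j}x$, and it is reduced exactly when $\beta_j\in C(x)$. We need two basic facts of Schubert geometry, for which we refer again to \cite{M1,M2,Ro,Ku3}.
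\begin{enumerate}
\item[(B1)] The complement $Z^\circ$ of $\bigcup Z_j$ is the $U$-orbit of $z=[\dot s_{i_1},\dots,\dot s_{i_\ell}]$. It is isomorphic to the quotient of $U$ by the subgroup attached to $\Psi(x)$. Consequently $k[Z^\circ]$ is the graded dual of $\UU_k^+/\UU_k^+\NN_x$.
\item[(B2)] There is a birational morphism $\pi$ from $Z_\bx$ onto a normal projective variety, the normalization of the Schubert variety of $x$. Every $L_\eta$ is a pullback under $\pi$. If $\bx[j]$ is not reduced, then $\pi(Z_j)$ has codimension at least two.
\end{enumerate}

\section{Demazure modules with real exponents}\label{sec:real}

\subsection{}
The following modules are the main tool of the paper.

\begin{defn}\label{def:M}
Let $x\in W$, $\nu\in P_\RR$ and $\zeta\in P$. We define $M(x,\nu,\zeta)_R$ to be the $\UU_R^+$-module generated by a vector $v$ of weight $\zeta$, subject to the relations
\[
\NN_xv=0,\qquad e_\beta^{(m)}v=0\quad\text{for }\beta\in C(x)\text{ and integers }m\ge0\text{ with }m>-\pair{x\nu}{\beta^\vee}.
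\]
For $\mu\in P^+$ we abbreviate $M_x(\mu)_R=M(x,\mu,x\mu)_R$.
\end{defn}

These modules commute with base change, and $\zeta$ only shifts the grading. We have $M(1,\nu,\zeta)_R=R_\zeta$.

We now work over $k$. For any word $\bx$, let $\fl{E_\bx(\nu)}=\sum\fl{m_j(\nu)}Z_j$ and
\[
H^q(\bx,\nu)=H^q\bigl(Z_\bx,\OO(\fl{E_\bx(\nu)})\bigr).
\]
The next proof adapts Polo's argument for ordinary Demazure modules \cite{Po}, \cite[Lemme 26]{M2}.

\begin{proposition}\label{prop:sections}
If $\bx$ is a reduced word for $x$, then $M(x,\nu,\zeta)\cong k_\zeta\otimes H^0(\bx,\nu)^*$.
\end{proposition}

\begin{proof}
Adding a small strictly dominant element to $\nu$ does not change the integers $\fl{m_j(\nu)}$, by \eqref{eq:m}. So we may assume that $\nu$ is rational. By (B1), the graded dual of $M(x,\nu,0)$ consists of those $f\in k[Z^\circ]$ that satisfy
\begin{equation}\label{eq:deg}
\deg_t f\bigl(u\exp(te_{\beta_j})z\bigr)\le m_j(\nu)\qquad\text{for all }u\in U(k)
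\end{equation}
whenever $\beta_j\in C(x)$. On the other hand, $H^0(\bx,\nu)$ consists of those $f\in k[Z^\circ]$ that satisfy
\begin{equation}\label{eq:ord}
\ord_{Z_j}f\ge-m_j(\nu)
\end{equation}
for all $j$. We show that these two spaces coincide.

The point $\exp(te_{\beta_j})z$ is obtained from $z$ by replacing $\dot s_{i_j}$ with $\exp(\pm te_{i_j})\dot s_{i_j}$. The closure of this affine line is therefore a projective line. Its point at infinity $z_j$ is obtained from $z$ by replacing $\dot s_{i_j}$ with $1$. There the line meets $Z_j$ transversally, and it meets no other boundary divisor. The same is true of its $U$-translates, so \eqref{eq:ord} implies \eqref{eq:deg} for each $j$.

If $\beta_j\in C(x)$, then the orbit of $z_j$ is dense in $Z_j$, by (B1) for $\bx[j]$. For $f\ne0$ and general $u$, the degree in \eqref{eq:deg} then equals $-\ord_{Z_j}f$. So \eqref{eq:deg} implies \eqref{eq:ord} for these $j$.

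Finally, suppose that $f\neq0$ satisfies \eqref{eq:ord} whenever $\beta_j\in C(x)$. By \eqref{eq:L} and (B2), we have $\dv f+E_\bx(\nu)=\pi^*G$ for a $\QQ$-Cartier divisor $G$. The only components of $\pi^*G$ that could have a negative coefficient are contracted by $\pi$. Hence $G=\pi_*\pi^*G$ is effective. As the target of $\pi$ is normal, $\pi^*G$ is effective too. Thus \eqref{eq:ord} holds for all $j$.
\end{proof}

\subsection{}
We need to know how $H^\bullet(\bx,\nu)$ behaves when a letter is added on the left, and when a letter is deleted.

\begin{lemma}\label{lem:rec}
Let $\bx=(i,\by)$, where $\by$ has product $y$. Let $\eta\in P$ satisfy $\pair{\eta}{\alpha_i^\vee}=\fl{\pair{y\nu}{\alpha_i^\vee}}$.
\begin{enumerate}
\item If $H^\bullet(\by,\nu)=0$, then $H^\bullet(\bx,\nu)=0$.
\item If $\by$ is reduced and $H^{>0}(\by,\nu)=0$, then $\DD_i^qM(y,\nu,\eta)\cong k_{s_i\eta}\otimes H^q(\bx,\nu)^*$ for all $q$.
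\item If $\bx$ is reduced, then $\DD_iM(y,\nu,\eta)\cong M(s_iy,\nu,s_i\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the fibration $Z_\bx=P_i\times^BZ_\by\to P_i/B$. The sheaf $\OO(\fl{m_1(\nu)}Z_1)$ is the pullback of $k_{s_i\eta}\otimes L_\eta$. The sheaf attached to the rest of $\fl{E_\bx(\nu)}$ is induced from $\OO(\fl{E_\by(\nu)})$. The Leray spectral sequence therefore reads
\[
k_{s_i\eta}\otimes R^p\ind_B^{P_i}\bigl(k_{-\eta}\otimes H^q(\by,\nu)\bigr)\Longrightarrow H^{p+q}(\bx,\nu).
\]
All three assertions follow from this and Proposition~\ref{prop:sections}.
\end{proof}

\begin{lemma}\label{lem:res}
Suppose that $m_j(\nu)\in\ZZ$, and let $x'$ be the product of $\bx[j]$. Then the coefficients of $E_{\bx[j]}(\nu)$ are congruent modulo $\ZZ$ to the corresponding numbers $m_a(\nu)$, $a\ne j$. Moreover there is a $B$-equivariant exact sequence
\[
0\to\OO(\fl{E_\bx(\nu)}-Z_j)\to\OO(\fl{E_\bx(\nu)})\to k_{x\nu-x'\nu}\otimes\OO_{Z_j}(\fl{E_{\bx[j]}(\nu)})\to0 .
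\]
\end{lemma}

\begin{proof}
Write $\nu=\eta+\nu'$ with $\eta\in P$ and $m_j(\nu')=0$. This is possible because $m_j$ is the pairing with a $W$-conjugate of a simple coroot. The $j$th reflection then acts trivially in the computation of the numbers $m_a(\nu')$ and of $x\nu'$. Hence $x\nu'=x'\nu'$, and $E_{\bx[j]}(\nu')$ has the coefficients $m_a(\nu')$, $a\neq j$. This gives the first assertion.

Now $\fl{E_\bx(\nu)}=E_\bx(\eta)+\fl{E_\bx(\nu')}$. The second summand does not involve $Z_j$, and it restricts to $\fl{E_{\bx[j]}(\nu')}$. By \eqref{eq:L}, the sheaf $\OO(E_\bx(\eta))$ restricts to $k_{x\eta-x'\eta}\otimes\OO(E_{\bx[j]}(\eta))$. This identifies the restriction of $\OO(\fl{E_\bx(\nu)})$ to $Z_j$.
\end{proof}

\subsection{}\label{sec:generic}
Call $\sigma\in P_\RR$ \emph{generic} if the numbers $\pair{\sigma}{\alpha_i^\vee}$ are positive and linearly independent over $\QQ$. Generic elements are dense in the dominant chamber. Fix one, and put
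\[
\nu_t=t\sigma-\rho\qquad(t>0).
\]
Distinct positive real coroots are not proportional. Consequently:
\begin{enumerate}
\item[(G)] For each $t>0$, at most one positive real root $\gamma$ has $\pair{\nu_t}{\gamma^\vee}\in\ZZ$.
\end{enumerate}
Let $\bx$ be reduced. By \eqref{eq:m}, each $m_j(\nu_t)$ is a strictly increasing affine function of $t$. Thus $\fl{E_\bx(\nu_t)}$ is a right-continuous step function of $t$, with finitely many jumps in any bounded interval. By (G), at each jump a single coefficient increases by one.

\begin{theorem}\label{thm:wall}
Let $\bx$ be a reduced word for $x$, and let $t>0$.
\begin{enumerate}
\item If $x\ne1$ and $t$ is small enough, then $H^\bullet(\bx,\nu_t)=0$.
\item We have $H^q(\bx,\nu_t)=0$ for all $q>0$.
\item Let $t'<t$ be close enough to $t$. If some $\beta\in C(x)$ has $m=-\pair{x\nu_t}{\beta^\vee}\in\ZZ$, then there is an exact sequence
\[
0\to M(s_\beta x,\nu_t,\zeta+m\beta)\to M(x,\nu_t,\zeta)\to M(x,\nu_{t'},\zeta)\to0 .
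\]
If there is no such $\beta$, then $M(x,\nu_t,\zeta)=M(x,\nu_{t'},\zeta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For small $t$ the last coefficient $m_\ell(\nu_t)$ lies in $(-1,0)$. The last letter of $\bx$ alone then gives the cohomology of $\OO_{\mathbb P^1}(-1)$, which is zero. So (1) follows from Lemma~\ref{lem:rec}(1).

We prove (2) by induction on $\ell=\ell(x)$, the case $\ell=0$ being trivial. Let $t$ be a jump, put $\nu=\nu_t$, and let $j$ be the unique index with $m_j(\nu)\in\ZZ$. Then $\fl{E_\bx(\nu_{t'})}=\fl{E_\bx(\nu)}-Z_j$, and Lemma~\ref{lem:res} gives a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^q(\bx,\nu_{t'})\to H^q(\bx,\nu)\to k_{-m_j(\nu)\beta_j}\otimes H^q(\bx[j],\nu)\to H^{q+1}(\bx,\nu_{t'})\to\cdots .
\end{equation}
If $\bx[j]$ is reduced, then $H^{>0}(\bx[j],\nu)=0$ by induction.

We claim that $H^\bullet(\bx[j],\nu)=0$ if $\bx[j]$ is not reduced. Let $(i,\by)$ be the shortest terminal segment of $\bx[j]$ that is not reduced. Then $\by$ is reduced, and its product is $y=s_iy'$ with $y'<y$. Put $c=\pair{y'\nu}{\alpha_i^\vee}$. The number $-c=\pair{y\nu}{\alpha_i^\vee}$ is a coefficient of $E_{\bx[j]}(\nu)$. By Lemma~\ref{lem:res} and the uniqueness of $j$, it is not an integer.

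Choose $\eta',\eta\in P$ with $\pair{\eta'}{\alpha_i^\vee}=\fl c$ and $\pair{\eta}{\alpha_i^\vee}=\fl{-c}$. By Lemma~\ref{lem:rec}(3), applied to a reduced word for $y$ beginning with $i$, the module $N=M(y,\nu,s_i\eta')$ is a $P_i$-module. We have
\[
M(y,\nu,\eta)=k_{\eta-s_i\eta'}\otimes N,\qquad \pair{\eta-s_i\eta'}{\alpha_i^\vee}=\fl{-c}+\fl c=-1 .
\]
So $\DD_i^qM(y,\nu,\eta)=0$ for all $q$, by (D3). Since $H^{>0}(\by,\nu)=0$ by induction, Lemma~\ref{lem:rec}(2) gives $H^\bullet((i,\by),\nu)=0$. Lemma~\ref{lem:rec}(1) now proves the claim.

In both cases, \eqref{eq:les} shows that the vanishing of $H^{>0}$ passes from $t'$ to $t$. It holds for small $t$ by (1), so it holds for all $t$. This proves (2).

Given (2), the sequence \eqref{eq:les} is short exact in degree zero. Dualizing it and applying Proposition~\ref{prop:sections} gives the sequence in (3). The last assertion of (3) is clear from Definition~\ref{def:M}.
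\end{proof}

\begin{corollary}\label{cor:free}
Suppose that $\nu+\rho$ is strictly dominant. Then $H^{>0}(\bx,\nu)=0$ for every reduced word $\bx$. The character of $M(x,\nu,\zeta)_k$ does not depend on $k$, and $M(x,\nu,\zeta)_\ZZ$ is free of finite rank over $\ZZ$.
\end{corollary}

\begin{proof}
Adding a small strictly dominant element to $\nu$, we may assume that $\nu+\rho$ is generic. Then Theorem~\ref{thm:wall} gives the vanishing, and it computes the character by a recursion that does not involve $k$. Each weight space of $M(x,\nu,\zeta)_\ZZ$ is finitely generated and has the same dimension over every field, so it is free.
\end{proof}

\subsection{}
We now specialize to dominant integral weights.

\begin{lemma}\label{lem:step}
Let $\mu\in P^+$. Then $\DD_iM_x(\mu)\cong M_{s_i*x}(\mu)$ and $\DD_i^1M_x(\mu)=0$. If $s_ix>x$, then the canonical map $M_x(\mu)\to\DD_iM_x(\mu)$ is injective. Its cokernel is
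\[
M(s_ix,\ \mu-\varepsilon x^{-1}\rho,\ s_ix\mu)\qquad\text{for small }\varepsilon>0 .
\]
\end{lemma}

\begin{proof}
If $s_ix>x$, the first two assertions follow from Lemma~\ref{lem:rec} with $\eta=x\mu$, together with Corollary~\ref{cor:free}. If $s_ix<x$, it follows that $M_x(\mu)=\DD_iM_{s_ix}(\mu)$ is a $P_i$-module, and (D2) applies.

Suppose that $s_ix>x$, and let $\bx'=(i,\bx)$ with $\bx$ a reduced word for $x$. The canonical map is dual to the restriction of sections from $Z_{\bx'}$ to $Z_1$. Put $\nu=\mu-\varepsilon x^{-1}\rho$. Passing from $\mu$ to $\nu$ lowers the first coefficient of $E_{\bx'}$ by $\varepsilon$. By \eqref{eq:m}, it raises the others by the amounts $\varepsilon\pair{\rho}{\beta^\vee}$, $\beta\in I(x)$. Hence $\fl{E_{\bx'}(\nu)}=E_{\bx'}(\mu)-Z_1$. The restriction map therefore has kernel $H^0(\bx',\nu)$, and it is surjective because $H^1(\bx',\nu)=0$.
\end{proof}

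The next proposition is essentially known, by work of Joseph, Polo, Kumar and Mathieu \cite{J1,Po,Ku1,M1,M2}. We include a proof because we need this precise form.

\begin{proposition}\label{prop:dem}
Let $\mu\in P^+$ and $x\in W$.
\begin{enumerate}
\item Over $k$ we have $\DD_\infty M_x(\mu)\cong\DD_\infty k_\mu\cong V(\mu)$.
\item Over any $R$, the assignment $v\mapsto v_{x\mu}$ defines an isomorphism $M_x(\mu)_R\cong V_x(\mu)_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first isomorphism in (1) follows from Lemma~\ref{lem:step} and \eqref{eq:Dinf}. By the same lemma, $L=\DD_\infty k_\mu$ is an increasing union of modules $M_u(\mu)$. So its character is independent of $k$. The natural map $L\to V(\mu)$ is onto, and the character of $V(\mu)$ is also independent of $k$. It therefore suffices to treat $k=\CC$.

In that case the operators $e_i,f_i,h$ on $L$ satisfy the defining relations of $\lie g$, except possibly the Serre relations among the $f_i$. For $i\ne j$, the operator $(\ad f_i)^{1-a_{ij}}f_j$ commutes with $e_i$ and strictly lowers the eigenvalue of $\alpha_i^\vee$. On a direct sum of finite-dimensional $\lie{sl}_2$-modules, such an operator kills all lowest weight vectors, and is therefore zero. Thus $L$ is an integrable $\lie g$-module generated by a highest weight vector of weight $\mu$. It is then a quotient of $V(\mu)$, and (1) follows.

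By Lemma~\ref{lem:step}, $M_x(\mu)$ embeds in $\DD_\infty M_x(\mu)=V(\mu)$. Its generator goes to a nonzero multiple of $v_{x\mu}$, which proves (2) over $k$. The case $k=\CC$ shows that $M_x(\mu)_\ZZ\to V(\mu)_\ZZ$ is well defined. By Lemma~\ref{lem:split} this map is a split injection of abelian groups, so (2) holds over any $R$.
\end{proof}

\section{Excellent filtrations}\label{sec:excellent}

\subsection{}
The following theorem answers Joseph's question for all Kac--Moody algebras.

\begin{theorem}\label{thm:excellent}
Let $\lie g$ be any Kac--Moody algebra and $R$ any commutative ring. Suppose that $\nu+\rho$ is strictly dominant and that $\zeta-x\nu$ is dominant. Then $M(x,\nu,\zeta)_R$ has an excellent filtration. In particular, for all $\lambda,\mu\in P^+$ and $w\in W$, the module
\[
v_\lambda\otimes V_w(\mu)_R\cong M(w,\mu,\lambda+w\mu)_R
\]
has an excellent filtration.
\end{theorem}

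\begin{example}\label{ex:sl2}
Let $\lie g=\lie{sl}_2$, and identify weights with numbers. For $\nu\geq0$, the module $M(s_1,\nu,\zeta)$ has weights $\zeta,\zeta+2,\dots,\zeta+2\fl\nu$. Take $\nu=\mu$ and $\zeta=\lambda-\mu<0$. As $\nu$ decreases, the top weights split off one at a time. The weight $\zeta-s_1\nu$ reaches zero at $\nu=\mu-\lambda$, and what remains at that moment is $V(\mu-\lambda)$. The proof below follows this pattern.
\end{example}

\subsection{}
We first work over $k$.

\begin{lemma}\label{lem:exact}
Suppose that the $B$-module $M''$ has an excellent filtration. Then so does $\DD_iM''$. Moreover, every exact sequence $0\to M'\to M\to M''\to0$ remains exact after applying $\DD_\infty$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:step} and Proposition~\ref{prop:dem}, $\DD_i^1$ kills Demazure modules and $\DD_i$ takes them to Demazure modules. By (D1), $\DD_i^1M''=0$ and $\DD_iM''$ has an excellent filtration. So $\DD_i$ preserves the exactness of the given sequence, and it preserves the hypothesis on the last term. Iterate and pass to the limit.
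\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:excellent} for $R=k$]
Replace $\nu$ by $\nu-x^{-1}\delta$, where $\delta$ is small and strictly dominant. This slightly increases the numbers $-\pair{x\nu}{\beta^\vee}$, $\beta\in I(x)$, so it does not change the module. It makes $\zeta-x\nu$ strictly dominant, and we can choose $\delta$ so that $\sigma=\nu+\rho$ is generic. In the notation of \S\ref{sec:generic}, it is thus enough to prove the following statement, for all $x$, $\zeta$ and $t>0$:
\begin{equation}\label{eq:claim}
\text{if $\zeta-x\nu_t$ is strictly dominant, then $M(x,\nu_t,\zeta)$ has an excellent filtration.}
\end{equation}

We use induction on $\ell(x)$. If $x=1$, then the module is $k_\zeta$, and $\pair{\zeta}{\alpha_i^\vee}>\pair{\nu_t}{\alpha_i^\vee}>-1$ for all $i$. So $\zeta\in P^+$, and $k_\zeta$ is a Demazure module.

Let $x\ne1$, and put $\lambda_r=\zeta-x\nu_r$ for $r>0$. The set of $r>0$ for which $\lambda_r$ is strictly dominant is an open interval containing $t$. Let $t_0\ge0$ be its left endpoint. Apply Theorem~\ref{thm:wall}(3) at each of the finitely many jumps $r\in(t_0,t]$. A nonzero kernel arising there has the form $M(x',\nu_r,\zeta')$, where $x'=s_\beta x$ is shorter than $x$ and $\zeta'=\zeta+m\beta$. Since $x'\nu_r=x\nu_r+m\beta$, we have $\zeta'-x'\nu_r=\lambda_r$. So this kernel has an excellent filtration by induction.

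It remains to treat the quotient $M(x,\nu_r,\zeta)$ for $r$ slightly larger than $t_0$. If $t_0=0$, this quotient is zero by Theorem~\ref{thm:wall}(1). Assume that $t_0>0$. By right-continuity the quotient is $M(x,\nu_{t_0},\zeta)$.

There is an index $i$ with $\pair{\lambda_{t_0}}{\alpha_i^\vee}=0$. For such an index $\pair{x\nu_{t_0}}{\alpha_i^\vee}=\pair{\zeta}{\alpha_i^\vee}$ is an integer, so $i$ is unique by (G). The function $r\mapsto\pair{\lambda_r}{\alpha_i^\vee}$ is increasing, and its slope is $-\pair{\sigma}{x^{-1}\alpha_i^\vee}$. Hence $x^{-1}\alpha_i$ is negative, that is, $y=s_ix<x$. Put $\eta=s_i\zeta$. Then $\pair{\eta}{\alpha_i^\vee}=\pair{y\nu_{t_0}}{\alpha_i^\vee}$, and Lemma~\ref{lem:rec}(3) gives
\begin{equation}\label{eq:reflect}
M(x,\nu_{t_0},\zeta)\cong\DD_iM(y,\nu_{t_0},\eta).
\end{equation}

By (G), the only positive real root $\gamma$ with $\pair{\nu_{t_0}}{\gamma^\vee}\in\ZZ$ is $y^{-1}\alpha_i$. This root is not of the form $-y^{-1}\beta$ with $\beta\in I(y)$. Therefore $M(y,\nu_{t_0},\eta)=M(y,\nu_r,\eta)$ for $r$ slightly smaller than $t_0$. For such $r$, consider the weight
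\[
\eta-y\nu_r=s_i\lambda_r .
\]
Its pairing with $\alpha_i^\vee$ is $-\pair{\lambda_r}{\alpha_i^\vee}>0$. Its pairings with the other simple coroots are positive because it is close to $s_i\lambda_{t_0}=\lambda_{t_0}$. It is thus strictly dominant, and $M(y,\nu_r,\eta)$ has an excellent filtration by induction. By Lemma~\ref{lem:exact}, so does the module \eqref{eq:reflect}. This proves \eqref{eq:claim}.
\end{proof}

\subsection{}
By Corollary~\ref{cor:free}, the next lemma gives Theorem~\ref{thm:excellent} over $\ZZ$. The case of any $R$ then follows by base change, since Demazure modules are free over $\ZZ$ and commute with base change.

\begin{lemma}\label{lem:lift}
Let $M$ be a $\UU^+$-module that is free of finite rank over $\ZZ$. If $k\otimes M$ has an excellent filtration for every $k$, then $M$ has one.
\end{lemma}

\begin{proof}
We use induction on the rank, and assume $M\neq0$. Every weight of $M$ has a dominant $W$-conjugate, which is the largest element of its orbit. Let $\gamma$ be maximal among these dominant conjugates. Let $\xi=x\gamma$ be minimal among the weights of $M$ that lie in $W\gamma$.

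Every vector of $M_\xi$ satisfies the defining relations of $M_x(\gamma)_\ZZ$. Indeed, a homogeneous element of $\NN_x$ of degree $\theta$ takes it to the weight $\xi+\theta$, and $x^{-1}(\xi+\theta)>\gamma$. Likewise, if $\beta\in C(x)$ and $m>p_\beta(\xi)$, then
\[
x^{-1}s_\beta(\xi+m\beta)=\gamma-(m-p_\beta(\xi))\,x^{-1}\beta>\gamma .
\]
By the choice of $\gamma$, neither $\xi+\theta$ nor $\xi+m\beta$ is a weight of $M$. Proposition~\ref{prop:dem} therefore gives a homomorphism
\[
\phi\colon V_x(\gamma)_\ZZ\otimes M_\xi\to M,\qquad v_{x\gamma}\otimes a\mapsto a .
\]

Fix an excellent filtration $(F_j)$ of $k\otimes M$. Suppose that a quotient $V_u(\gamma')$ has $\xi$ as a weight. Then $\gamma'\ge\gamma$ and $u\gamma'\le\xi$. By the choice of $\gamma$ and $\xi$, this forces $\gamma'=\gamma$ and $u\gamma'=\xi$, so the quotient is $V_x(\gamma)$. Now filter the source of $k\otimes\phi$ by the submodules $V_x(\gamma)\otimes(F_j)_\xi$. Each induced map
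\[
V_x(\gamma)\otimes(F_j/F_{j-1})_\xi\to F_j/F_{j-1}
\]
either is an isomorphism or has zero source. Hence $k\otimes\phi$ is injective, and its cokernel is filtered by the remaining quotients.

By Lemma~\ref{lem:split}, $\phi$ is injective with cokernel free over $\ZZ$. The inductive hypothesis applies to this cokernel.
\end{proof}

\begin{rem}
The line $v_\lambda$ in Theorem~\ref{thm:excellent} cannot be replaced by an arbitrary Demazure module. Hodges \cite{Ho} has shown that such tensor products can fail to have even the weaker Schubert filtrations proposed by Polo.
\end{rem}

\section{A presentation for Kostant--Kumar modules}\label{sec:pres}

\subsection{}
We can now state the main theorem.

\begin{theorem}\label{thm:pres}
Let $\lie g$ be any Kac--Moody algebra and $R$ any commutative ring. Let $\lambda,\mu\in P^+$ and $w\in W$. Let $J_R$ be the left ideal of $\UU_R$ generated by
\begin{enumerate}
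\item $e_\beta^{(m)}$, for $\beta\in C(w)$ and $m>p_\beta(w\mu)$;
\item $f_i^{(m)}$, for $1\le i\le n$ and $m>\pair{\lambda}{\alpha_i^\vee}+q_{\alpha_i}(w\mu)$;
\item the elements of $\NN_w$;
\item $\binom hm-\binom{\pair{\lambda+w\mu}{h}}{m}$, for $h\in P^\vee$ and $m\ge1$.
\end{enumerate}
Then $J_R$ is the annihilator of $v_\lambda\otimes v_{w\mu}$, so that $K(\lambda,w,\mu)_R\cong\UU_R/J_R$. Moreover $K(\lambda,w,\mu)_\ZZ$ is a direct summand of the abelian group $V(\lambda)_\ZZ\otimes V(\mu)_\ZZ$, and $K(\lambda,w,\mu)_R\cong R\otimes K(\lambda,w,\mu)_\ZZ$.
\end{theorem}

\begin{corollary}\label{cor:finite}
Let $\lie g$ be any Kac--Moody algebra. The annihilator of $v_\lambda\otimes v_{w\mu}$ in $\lie{Ug}$ is generated by the following finite-dimensional set of relations:
\begin{enumerate}
\item $e_\beta^{\,p_\beta(w\mu)+1}$, for $\beta\in C(w)$;
\item $f_i^{\,\pair{\lambda}{\alpha_i^\vee}+q_{\alpha_i}(w\mu)+1}$, for $1\le i\le n$;
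\item $\lie g_\alpha$, for $\alpha\in\Psi(w)$ with $\hgt\alpha\le\hgt(\mu-w\mu)+1$;
\item $h-\pair{\lambda+w\mu}{h}$, for $h\in\lie h$.
\end{enumerate}
It is also generated by the larger list of \cite[Theorem 4.2]{GRV}, in which the relations
\[
e_\alpha^{\,p_\alpha(w\mu)+1}\qquad\text{and}\qquad f_\alpha^{\,\pair{\lambda}{\alpha^\vee}+q_\alpha(w\mu)+1}
\]
are imposed for all positive real roots $\alpha$, and $\lie g_\alpha$ for all positive imaginary roots $\alpha$, together with \textup{(4)}.
\end{corollary}

\begin{proof}
Without the bound on the height in (3), the first assertion is Theorem~\ref{thm:pres} for $R=\CC$. Put $d=\hgt(\mu-w\mu)$. Let $A'\subseteq A$ be the left ideals of $\lie{Un}^+$ generated by (1) and (3), with and without that bound. They agree in heights at most $d+1$. By Proposition~\ref{prop:dem}, $A$ is the annihilator of $v_{w\mu}$, so it contains all elements of height $d+1$. As the $e_i$ generate $\lie{Un}^+$, the ideal $A'$ contains all elements of height greater than $d$. Hence $A'=A$.

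The larger list contains ours, because $p_\alpha(w\mu)=0$ for real $\alpha\in\Psi(w)$. Its real root relations kill $v_\lambda\otimes v_{w\mu}$ by the representation theory of $\lie{sl}_2$. The positive imaginary roots lie in $\Psi(w)$, so their root spaces kill it too.
\end{proof}

\begin{rem}
For $w=1$, the list in Corollary~\ref{cor:finite} is exactly the usual presentation of $V(\lambda+\mu)$. For the longest element of a finite Weyl group, $\Psi(w)$ is empty and $C(w)$ is the set of simple roots. The list is then exactly the classical presentation of $V(\lambda)\otimes V(\mu)$ recalled in \cite[Remark 4.4]{GRV}. We do not claim that the list is irredundant for every $\lambda$, $w$ and $\mu$.
\end{rem}

\subsection{}
The main step in the proof of Theorem~\ref{thm:pres} is a universal property of $K(\lambda,w,\mu)$. Descriptions of this kind go back to the geometric proofs of the PRV conjecture \cite{Ku2,M2}. We work over $k$.

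\begin{proposition}\label{prop:univ}
The natural map $\DD_\infty(v_\lambda\otimes V_w(\mu))\to K(\lambda,w,\mu)$ is an isomorphism.
\end{proposition}

\begin{proof}
The map is onto, by \S\ref{sec:functors}. Put $u_0=w$ and $u_r=s_{i_r}*u_{r-1}$, where $(i_r)$ is the sequence that defines $\DD_\infty$. By Lemma~\ref{lem:step} and Proposition~\ref{prop:dem}, $V(\mu)$ is the increasing union of the $V_{u_r}(\mu)$. Together with \eqref{eq:Dinf}, this gives
\[
\varinjlim_r\DD_\infty(k_\lambda\otimes V_{u_r}(\mu))=\DD_\infty(k_\lambda\otimes V(\mu))=\DD_\infty k_\lambda\otimes V(\mu)=V(\lambda)\otimes V(\mu).
\]
It therefore suffices to show that
\begin{equation}\label{eq:inj}
\DD_\infty(k_\lambda\otimes V_u(\mu))\to\DD_\infty(k_\lambda\otimes V_{s_iu}(\mu))
\end{equation}
is injective whenever $s_iu>u$.

Suppose that $\pair{\lambda}{\alpha_i^\vee}=0$. Then $k_\lambda$ is a $P_i$-module, so $k_\lambda\otimes V_{s_iu}(\mu)=\DD_i(k_\lambda\otimes V_u(\mu))$. In this case \eqref{eq:inj} is an isomorphism, by \eqref{eq:Dinf}.

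Suppose that $\pair{\lambda}{\alpha_i^\vee}>0$. By Lemma~\ref{lem:step}, the quotient of $k_\lambda\otimes V_{s_iu}(\mu)$ by $k_\lambda\otimes V_u(\mu)$ is $M(s_iu,\nu,\zeta)$, where $\nu=\mu-\varepsilon u^{-1}\rho$ and $\zeta=\lambda+s_iu\mu$. For small $\varepsilon$, the weight $\nu+\rho$ is strictly dominant, and so is
\[
\zeta-s_iu\nu=\lambda+\varepsilon s_i\rho .
\]
The quotient thus has an excellent filtration by Theorem~\ref{thm:excellent}. Lemma~\ref{lem:exact} now shows that \eqref{eq:inj} is injective.
\end{proof}

\subsection{}
We finish the proof of Theorem~\ref{thm:pres}. Let $Y_R=\UU_R/J_R=R\otimes Y_\ZZ$, graded so that its generator $y$ has weight $\lambda+w\mu$.

The vector $v_\lambda\otimes v_{w\mu}$ satisfies (4) because of its weight. It satisfies (1) and (3) by Proposition~\ref{prop:dem}. It satisfies (2) because
\[
f_i^{(m)}(v_\lambda\otimes v_{w\mu})=\sum_{a+b=m}f_i^{(a)}v_\lambda\otimes f_i^{(b)}v_{w\mu},
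\]
and a term can be nonzero only if $a\le\pair{\lambda}{\alpha_i^\vee}$ and $b\le q_{\alpha_i}(w\mu)$. We obtain a homomorphism
\[
\psi_R\colon Y_R\to V(\lambda)_R\otimes_R V(\mu)_R
\]
with image $K(\lambda,w,\mu)_R$.

By the relations (1) and (3), $\UU_R^+y$ is a quotient of $v_\lambda\otimes V_w(\mu)_R$. Since $Y_R=\UU_R^-\UU_R^+y$, the weight spaces of $Y_R$ are finitely generated over $R$, and $\UU_R^+$ acts locally finitely. For $a\in\UU$ we have
\[
f_i^{(m)}a=\sum_{r=0}^m\frac{(\ad f_i)^r(a)}{r!}\,f_i^{(m-r)},
\]
where the elements $(\ad f_i)^r(a)/r!$ lie in $\UU$ and vanish for large $r$. With (2), this shows that $f_i^{(m)}ay=0$ for all large $m$. Hence $Y_k$ is integrable.

The map $v_\lambda\otimes V_w(\mu)\to Y_k$ therefore extends to a surjection $\DD_\infty(v_\lambda\otimes V_w(\mu))\to Y_k$. Its composite with $\psi_k$ is injective by Proposition~\ref{prop:univ}. So $\psi_k$ is injective for every $k$. By Lemma~\ref{lem:split}, $\psi_\ZZ$ is a split injection of abelian groups. Hence $\psi_R=R\otimes\psi_\ZZ$ is injective for every $R$, and all assertions of the theorem follow. \qed

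\section{Weyl filtrations, multiplicities and canonical morphisms}\label{sec:appl}

\subsection{}
In positive characteristic, Kostant--Kumar modules need not be semisimple. The following statement takes the place of their decomposition into irreducibles.

\begin{theorem}\label{thm:weyl}
Let $V_{u_j}(\gamma_j)_\ZZ$, $1\le j\le r$, be the quotients of an excellent filtration of $v_\lambda\otimes V_w(\mu)_\ZZ$. Then, for every $R$, the module $K(\lambda,w,\mu)_R$ has a filtration with quotients $V(\gamma_1)_R,\dots,V(\gamma_r)_R$.
\end{theorem}

\begin{proof}
Let $0=F_0\subset\dots\subset F_r$ be the given filtration, and put $K_j=\UU F_j\subseteq V(\lambda)_\ZZ\otimes V(\mu)_\ZZ$. By Lemma~\ref{lem:exact} and Propositions~\ref{prop:dem} and~\ref{prop:univ}, the modules $\DD_\infty(k\otimes F_j)$ form a filtration of $K(\lambda,w,\mu)_k$ with quotients $V(\gamma_j)_k$. The $j$th term is the image of $k\otimes K_j$. Its character $\sum_{a\le j}\ch V(\gamma_a)$ is independent of $k$, and the case $k=\CC$ shows that this is the character of $K_j$.

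By Lemma~\ref{lem:split}, each $K_j$ is a direct summand of the abelian group $V(\lambda)_\ZZ\otimes V(\mu)_\ZZ$. Thus $K_j/K_{j-1}$ is a lattice in $V(\gamma_j)_\CC$. It is generated over $\UU$ by a vector of weight $u_j\gamma_j$, so it is isomorphic to $V(\gamma_j)_\ZZ$. Now tensor with $R$ and use Theorem~\ref{thm:pres}.
\end{proof}

\begin{rem}
Over $k$, the proof of Proposition~\ref{prop:univ} and Lemma~\ref{lem:exact} show that the cokernel of \eqref{eq:inj} is filtered by Weyl modules. Hence $V(\lambda)_k\otimes V(\mu)_k$ has an exhaustive increasing filtration by Weyl modules, for every generalized Cartan matrix. In finite type this is Mathieu's theorem \cite{M4}. For symmetrizable $\lie g$ it also follows from the theory of based modules \cite[Chapter 27]{Lu}, \cite{BW}.
\end{rem}

\subsection{}
Proposition~\ref{prop:univ} extends Kumar's restriction isomorphism \cite{Ku2}, and its symmetric Kac--Moody version \cite[Theorem 4.6]{GRV}, to all types and all characteristics.

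\begin{corollary}\label{cor:hom}
For every integrable $\UU_k$-module $N$, restriction is an isomorphism
\[
\Hom_{\UU_k}(K(\lambda,w,\mu),N)\xrightarrow{\ \sim\ }\Hom_B(v_\lambda\otimes V_w(\mu),N).
\]
In particular, if $k=\CC$ and $\lie g$ is symmetrizable, then the multiplicity of $V(\gamma)$ in $K(\lambda,w,\mu)$ equals
\[
\dim\bigl\{v\in V(\gamma)_{\lambda+w\mu}:\ \lie n_wv=0\ \text{ and }\ e_\beta^{\,p_\beta(w\mu)+1}v=0\text{ for }\beta\in C(w)\bigr\}.
\]
\end{corollary}

\begin{proof}
By (D2), a $B$-linear map between integrable modules is $\UU_k$-linear. The first assertion thus follows from Proposition~\ref{prop:univ} and the adjunction for $\DD_\infty$. The second follows from the first, complete reducibility and Proposition~\ref{prop:dem}.
\end{proof}

\subsection{}
Finally, the criterion for canonical morphisms in \cite[Proposition 6.2]{GRV} now holds with no restriction on $\lie g$, by the same argument.

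\begin{corollary}
Let $\lie g$ be any Kac--Moody algebra. There is a $\lie g$-linear map $K(\lambda_1,w_1,\mu_1)\to K(\lambda_2,w_2,\mu_2)$ taking $v_{\lambda_1}\otimes v_{w_1\mu_1}$ to $v_{\lambda_2}\otimes v_{w_2\mu_2}$ if and only if
\[
\lambda_1+w_1\mu_1=\lambda_2+w_2\mu_2\qquad\text{and}\qquad p_\alpha(w_1\mu_1)\ge p_\alpha(w_2\mu_2)
\]
for all positive real roots $\alpha$.
\end{corollary}

\begin{proof}
The conditions are necessary, because $p_\alpha(w\mu)$ is the largest $m$ such that $e_\alpha^m(v_\lambda\otimes v_{w\mu})\ne0$. Conversely, suppose that they hold. In view of the identity
\[
\pair{\lambda}{\alpha^\vee}+q_\alpha(w\mu)=\pair{\lambda+w\mu}{\alpha^\vee}+p_\alpha(w\mu),
\]
the second generator satisfies the larger list of relations in Corollary~\ref{cor:finite} for the first.
\end{proof}

\end{document}
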